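\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Fb}{\bar{\mathbb F}_p}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\pit}{\pi_1^{\mathrm t}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Recognizing curves over $\Fb$ from their geometric fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the tame fundamental group of a hyperbolic curve over an algebraically closed field of characteristic $p$ detects whether the curve is defined over $\Fb$. This is the transcendence degree zero case of Tamagawa's essential dimension conjecture, in every genus. More generally, the tame fundamental group of a hyperbolic curve over $\Fb$ surjects onto those of only finitely many curves of the same type, and these are all defined over $\Fb$.
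\end{abstract}

\maketitle

\section{Introduction}

In characteristic zero, the geometric fundamental group of a smooth curve depends only on its type $(g,n)$, that is, on the genus and the number of punctures. In characteristic $p$ the tame fundamental group varies with the moduli, and Tamagawa \cite{Tam02} conjectured that it determines a hyperbolic curve (one with $2g-2+n>0$) as a scheme. A weaker prediction, known as his essential dimension conjecture, is that it determines the transcendence degree of the smallest algebraically closed field of definition. The best result known in every genus is the finiteness theorem of Tamagawa \cite{Tam04}, which extends work of Raynaud \cite{Ray02} and of Pop and Sa\"idi \cite{PS03}: only finitely many hyperbolic curves over $\Fb$ have a given tame fundamental group. Its proof compares a curve with its own specializations, and it leaves open whether a curve over $\Fb$ can have the same group as a curve with transcendental moduli. This was ruled out in genus zero in \cite{Tam03}, and Yang \cite{Yan20} has announced the case of genus one. We know of no earlier result in higher genus. There is also a Hom-version of Tamagawa's conjecture \cite{HYZ,Yan20}. For a curve over $\Fb$, it predicts that the tame fundamental group surjects onto that of no other curve of the same type, up to isomorphism of schemes. Hu, Yang and Zong \cite{HYZ} proved this in genus zero.

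We prove two results, for every hyperbolic type and every $p$. The first is that if the tame fundamental group of a curve over $\Fb$ has an open homomorphism to that of a curve of the same type, over any algebraically closed field of characteristic $p$, then the second curve is also defined over $\Fb$ (Theorem~\ref{main}). This settles the essential dimension conjecture when one of the two curves is defined over $\Fb$. The second is that there are only finitely many possibilities for the second curve, and that finitely many finite groups suffice to exclude all the others (Theorem~\ref{finite}). This gives the Hom-version for curves over $\Fb$ up to a finite ambiguity, and it contains the finiteness theorem. We do not remove that ambiguity, and we do not distinguish between different positive transcendence degrees.

As in \cite{PS03,Ray02,Tam04}, we use characters of the fundamental group to locate torsion points on Raynaud's theta divisor, and we play Hrushovski's Mordell--Lang theorem against the abundance of torsion points over $\Fb$. Translates of abelian subvarieties inside the theta divisor are a known obstacle to this method (see \cite{Ton10}). The new ingredient is a Bertini theorem (Theorem~\ref{bertini}) that removes them after passing to a cyclic cover.

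\section{Theta divisors}

Let $k$ be an algebraically closed field containing $\Fb$. Let $X$ be a smooth, projective, connected curve over $k$ of genus $g\ge2$, with Jacobian $J=J_X$ and principal polarization $\theta$. We identify points of $J$ with line bundles of degree zero. Covers are connected, and $\ell$ always denotes a prime different from $p$. For an abelian variety $A$, we write $A[p']$ for the group of torsion points of order prime to $p$.

Let $V$ be a non-zero vector bundle on $X$ of Euler characteristic zero. Locally for $M\in J$, the cohomology of $V\otimes M$ is computed, compatibly with base change, by a square matrix of regular functions. The determinant defines a closed subscheme $\Theta_V\subset J$, whose points are the $M$ with $H^0(X,V\otimes M)\ne0$. We say that $V$ \emph{has a theta divisor} if $\Theta_V\neq J$. In that case $\Theta_V$ is an effective divisor algebraically equivalent to $\rank(V)\theta$ \cite[\S1.8]{Ray82}.

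\begin{Definition}
For a non-zero abelian subvariety $A\subset J$, let $\Theta_V^A$ be the scheme-theoretic intersection $\bigcap_{a\in A(k)}(\Theta_V-a)$. As a set, it is the union of the translates of $A$ contained in $\Theta_V$. Put $e_A(V)=\dim\Theta_V^A$, with $\dim\emptyset=-1$.
\end{Definition}

Thus $V$ has a theta divisor if and only if $e_J(V)=-1$.

Let $f:Y\to X$ be an \'etale cover, and write $u=f^*:J\to J_Y$. For $L\in J_Y$, the projection formula gives an equality of sets
\begin{equation}\label{slice}
\Theta_{V\otimes f_*L}=\{x\in J: L+u(x)\in\Theta_{f^*V}\}.
\end{equation}
It follows that
\begin{equation}\label{closed}
\{L\in J_Y: e_A(V\otimes f_*L)\ge0\}=\Theta_{f^*V}^{u(A)}+u(J),
\end{equation}
which is a closed subset of $J_Y$.

A point $\eta\in J[p']$ of order $N$ determines a cyclic \'etale cover $f:Y\to X$ of degree $N$, with $f_*\OO_Y=\bigoplus_{j \bmod N}\eta^{\otimes j}$. For this cover, $u$ is \'etale onto its image and its kernel is generated by $\eta$. If $V$ has a theta divisor then so does $f^*V$, and taking the determinant of a direct sum gives an equality of divisors
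\begin{equation}\label{sum}
u^*\Theta_{f^*V}=\sum_{j\bmod N}(\Theta_V-j\eta).
\end{equation}

We can now state the Bertini theorem.

\begin{Theorem}\label{bertini}
Suppose that $V$ has a theta divisor, and let $A\subset J$ be a non-zero abelian subvariety. There is a constant $c$ such that, for every $\ell$, all but at most $c\ell^{2g-1}$ points $\eta\in J[\ell]$ have the following property. If $f:Y\to X$ is the cover determined by $\eta$, then
\[
e_A(V\otimes f_*L)\le\max\{e_A(V)-1,\,-1\}
\]
for all $L$ in a dense open subset of $J_Y$.
\end{Theorem}

\begin{proof}
By enlarging $c$, we may assume that $\ell$ is large and $\eta\ne0$. Put
\[
H=\Theta_V^A,\qquad H_Y=\Theta_{f^*V}^{u(A)},\qquad Q=u(J),\qquad P=J_Y/Q,
\]
and let $e=\dim H$. By \eqref{slice}, the fibre of $H_Y\to P$ over the image of $L$ has dimension $e_A(V\otimes f_*L)$. Since $A$ is irreducible, \eqref{sum} shows that the fibre $H_Y\cap Q$ over $0$ is equal to $u(H)$ as a set, so it has dimension $e$. The map $H_Y\to P$ is proper, so its general fibre has dimension at most $e$. This proves the theorem when $H$ is empty. Assume from now on that $H\neq\emptyset$. We must show that for most $\eta$ the general fibre does not have dimension $e$.

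We first describe the points $\eta$ to be used. Let $r=g-e\ge1$. Let $H_1,\dots,H_s$ be the irreducible components of $H$ of dimension $e$, and let $m_i$ be the length of $H$ at the generic point of $H_i$. Each $H_i$ is stable under translation by $A$. Consider the finitely many non-zero cycles
\begin{equation}\label{cycles}
n_1[H_1]+\dots+n_s[H_s],\qquad 0\le n_i\le m_i.
\end{equation}
They do not depend on $\ell$ or $\eta$. After trivializing the Tate twist, the cohomology class of such a cycle is an alternating $2r$-form $\beta$ on the Tate module $T_\ell J$, with values in $\Z_\ell$. Let $\bar\beta$ be its reduction, a form on $J[\ell]$. The product $\beta\cdot\theta^e$ is a positive integer independent of $\ell$, so $\bar\beta\ne0$ for large $\ell$. The cycle is a pullback from $J/A$, so
\begin{equation}\label{killA}
\bar\beta(a,\,\cdot\,,\dots,\,\cdot\,)=0\qquad\text{for all }a\in A[\ell].
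\end{equation}
We impose three conditions on $\eta$:
\begin{enumerate}
\item[(a)] $H_i+j\eta\not\subset H$ for all $i$ and all $j\not\equiv0\pmod\ell$;
\item[(b)] $\eta$ is not orthogonal to $A[\ell]$ under the Weil pairing;
\item[(c)] $\bar\beta(\eta,\,\cdot\,,\dots,\,\cdot\,)\ne0$ for each of the cycles \eqref{cycles}.
\end{enumerate}
The set of $t\in J$ with $H_i+t\subset H$ is a union of at most $s$ cosets of the stabilizer of $H_i$, a closed subgroup of dimension less than $g$. It therefore contains $O(\ell^{2g-2})$ points of $J[\ell]$, and (a) excludes $O(\ell^{2g-1})$ points. Conditions (b) and (c) exclude a bounded number of proper subspaces of $J[\ell]$. So it suffices to treat the $\eta$ that satisfy all three conditions.

Suppose that the general fibre of $H_Y\to P$ has dimension $e$. Let $Z$ be the reduced union of the components of $H_Y$ that dominate $P$ and have dimension $e+\dim P$. It is non-empty and of pure codimension $r$ in $J_Y$. A generator $\sigma$ of the Galois group of $f$ preserves $\Theta_{f^*V}$ and fixes $Q$ pointwise, so it preserves $Z$. Since $Z\to P$ is surjective and $Z\cap Q\subset u(H)$, the intersection $Z\cap Q$ is non-empty and proper. Its components are among the $u(H_i)$, which are distinct by (a). Write
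\[
Z\cdot Q=\sum_i n_i[u(H_i)].
\]

We claim that $n_i\le m_i$. For $j\not\equiv0$, the variety $H_i+j\eta$ is $A$-stable and is not contained in $H$, so it is not contained in $\Theta_V$. Hence the generic point of $H_i$ lies on none of the divisors $\Theta_V-j\eta-a$ with $j\not\equiv0$ and $a\in A(k)$. By \eqref{sum}, the schemes $u^{-1}(H_Y)$ and $H$ have the same local ring at this point. As $u:J\to Q$ is \'etale, $H_Y\cap Q$ has length $m_i$ at the generic point of $u(H_i)$. The multiplicity of a component of $Z\cdot Q$ is positive and at most the length of $Z\cap Q$ there \cite[Proposition 7.1]{Ful98}. Since $Z$ is a closed subscheme of $H_Y$, the claim follows.

Thus $\sum n_i[H_i]$ is one of the cycles \eqref{cycles}. Let $\beta$ be its class, and let $\gamma$ be the class of $Z$, a $\sigma$-invariant alternating $2r$-form on $T_\ell J_Y$. The pullback of $[u(H_i)]$ to $J$ is $\sum_j[H_i+j\eta]$, and translations act trivially on cohomology. Therefore
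\[
u^*\gamma=\ell\beta .
\]
Lift $\eta$ to $x\in T_\ell J$. Since $u(\eta)=0$, we have $u(x)=\ell y$ for some $y\in T_\ell J_Y$, and $y$ is fixed by $\sigma$. For $z\in T_\ell J_Y$ and $x_3,\dots,x_{2r}\in T_\ell J$, the invariance of $\gamma$ gives
\begin{align*}
\ell\,\beta(x,\Nm z,x_3,\dots,x_{2r})
&=\gamma\Bigl(\ell y,\sum_{i=0}^{\ell-1}\sigma^iz,u(x_3),\dots,u(x_{2r})\Bigr)\\
&=\ell^2\,\gamma\bigl(y,z,u(x_3),\dots,u(x_{2r})\bigr).
\end{align*}
So $\bar\beta(\eta,w,\,\cdot\,,\dots,\,\cdot\,)=0$ for all $w\in\Nm(J_Y[\ell])$. The maps $\Nm$ and $u$ are adjoint for the Weil pairings, so $\Nm(J_Y[\ell])$ is the hyperplane $\eta^\perp$. The same vanishing holds for $w\in A[\ell]$ by \eqref{killA}, and $\eta^\perp+A[\ell]=J[\ell]$ by (b). It therefore holds for all $w$, which contradicts (c).
\end{proof}

Since most points $\eta$ work, we can treat two unrelated curves at once.

\begin{Lemma}\label{pair}
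Let $X,X'$ be curves as above, of the same genus but possibly over different fields, and let $\psi:J[p']\to J'[p']$ be a group isomorphism. Let $V,V'$ be vector bundles on $X,X'$ having theta divisors, and let $\mathcal A,\mathcal A'$ be finite sets of non-zero abelian subvarieties of $J,J'$. Then there is $\eta\in J[p']$ such that, if $f:Y\to X$ and $f':Y'\to X'$ are the covers determined by $\eta$ and $\psi(\eta)$, we have
\[
e_A(V\otimes f_*L)=e_{A'}(V'\otimes f'_*L')=-1\qquad(A\in\mathcal A,\ A'\in\mathcal A')
\]
for all $L$ and $L'$ in dense open subsets of $J_Y$ and $J_{Y'}$.
\end{Lemma}

\begin{proof}
We may assume that $J\in\mathcal A$ and $J'\in\mathcal A'$. For a large prime $\ell_1$, some $\eta_1\in J[\ell_1]$ satisfies Theorem~\ref{bertini} for $V$ and every $A$, while $\psi(\eta_1)$ satisfies it for $V'$ and every $A'$. Let $f_1,f_1'$ be the two covers. Replace $V,V'$ by $V\otimes f_{1*}L_1$ and $V'\otimes f'_{1*}L'_1$, for general $L_1,L_1'$. The new bundles have theta divisors. Each $e_A$ or $e_{A'}$ that was non-negative has dropped, and the others remain $-1$.

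Repeat this with distinct primes until, after $m$ steps, all these numbers are $-1$. Put $\eta=\eta_1+\dots+\eta_m$. Then $f$ is the fibre product of the $f_i$, and $\bigotimes_i f_{i*}L_i=f_*L$, where $L$ is the tensor product of the pullbacks of the $L_i$. The same holds on $X'$. So the conclusion holds for one pair $L,L'$, and it is an open condition by \eqref{closed}.
\end{proof}

We will apply this to the bundle $B_X=F_*\OO_X/\OO_X$, where $F$ is the absolute Frobenius of $X$. It has rank $p-1$ and Euler characteristic zero, and $f^*B_X=B_Y$ for every \'etale cover $f:Y\to X$.

\begin{Theorem}[{\cite[Th\'eor\`eme 4.1.1]{Ray82}}]
The bundle $B_X$ has a theta divisor.
\end{Theorem}

We write $\Theta_X$ for this divisor. For non-zero $L\in J[p']$, the spaces $H^1(X,L)$ and $H^1(X,L^{\otimes p})$ have dimension $g-1$. The sequence $0\to L\to F_*L^{\otimes p}\to B_X\otimes L\to0$ shows that
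\begin{equation}\label{frob}
F:H^1(X,L)\to H^1(X,L^{\otimes p})\text{ is bijective}\iff L\notin\Theta_X .
\end{equation}

\section{Torsion points}

We say that an irreducible closed subvariety of an abelian variety $A$ \emph{generates} $A$ if it lies in no translate of a proper abelian subvariety. We call an abelian variety over $k$ \emph{isotrivial} if it is isogenous to one defined over $\Fb$. An abelian subvariety of a semiabelian variety defined over $\Fb$ is itself defined over $\Fb$, being the closure of its prime-to-$p$ torsion points. In particular, abelian subvarieties of isotrivial abelian varieties are isotrivial.

The following count goes back to \cite[\S4.3]{Ray82}.

\begin{Lemma}\label{count}
Let $Z$ be a proper closed subset of an abelian variety $A$ of dimension $d\geq 1$. The number of $y\in A[\ell]$ such that $jy\in Z$ for some $j\not\equiv0\pmod\ell$ is $O(\ell^{2d-1})$.
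\end{Lemma}

\begin{proof}
We may assume that $Z$ is a divisor. Fix a projective embedding of $A$, with hyperplane class $h$. Choose $d-1$ hyperplanes through $0$ whose intersection meets $[\ell](Z)$ in a finite set. Their pullbacks by $[\ell]$ have class $\ell^2h$, and they cut out on $Z$ a finite set containing $Z\cap A[\ell]$. So $\#(Z\cap A[\ell])\le\ell^{2d-2}(Z\cdot h^{d-1})$. There are $\ell-1$ values of $j$.
\end{proof}

Over $\Fb$, a generating subvariety has many prime-to-$p$ torsion points. Results of this kind are due to Anderson and Indik \cite{AI85}, Bogomolov and Tschinkel \cite{BT05} and Poonen \cite{Poo05}. We include a proof of the version that we need.

\begin{Lemma}\label{many}
Let $A$ be an abelian variety over $\Fb$, and suppose that $D\subset A$ generates $A$. Then every $t\in A[\ell^\infty]$ is the $\ell$-primary component of a point of $D\cap A[p']$.
\end{Lemma}

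\begin{proof}
Let $D^\circ$ be the smooth locus of $D$, and let $I$ be the image of $\pi_1(D^\circ)$ in the abelian group $\pi_1(A)$. For some $m$ the sum map $(D^\circ)^m\to A$ is dominant, so its image on fundamental groups is open. That image lies in $I$, because $\pi_1(A^m)=\pi_1(A)^m$. Hence $I$ is open, and by the Lang--Serre theorem it corresponds to an isogeny $\tilde A\to A$. The inclusion of $D^\circ$ lifts to a map $\iota:D^\circ\to\tilde A$ that is surjective on fundamental groups. Lift $t$ to $\tilde t\in\tilde A[\ell^\infty]$.

Choose a finite field $\F_q$ over which $\tilde A$, $D^\circ$, $\iota$, $\tilde t$ and all points of $\tilde A(\Fb)$ killed by $p\ell$ are defined. For $x\in\tilde A(\Fb)$, let $x^\natural$ be the sum of its $p$-primary and $\ell$-primary components. The Galois group of $\F_q$ acts on the $p$-power torsion points through a pro-$p$ group, and similarly for $\ell$. So if $n$ is prime to $p\ell$ and $x\in\tilde A(\F_{q^n})$, then $x^\natural$ is defined over $\F_q$ and $\Tr(x)^\natural=nx^\natural$, where $\Tr$ is the trace to $\tilde A(\F_q)$.

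The Lang isogeny is a geometrically connected Galois cover of $\tilde A$ with group $\tilde A(\F_q)$, in which the Frobenius at $x\in\tilde A(\F_{q^n})$ is $\Tr(x)$. Its pullback by $\iota$ is geometrically connected. By the Chebotarev density theorem, $\Tr\circ\,\iota:D^\circ(\F_{q^n})\to\tilde A(\F_q)$ is surjective for all large $n$. Take such an $n$ prime to $p\ell$, and a point $z$ with $\Tr(\iota(z))=n\tilde t$. Then $\iota(z)^\natural=\tilde t$, so $z$ has $p$-primary component $0$ and $\ell$-primary component $t$.
\end{proof}

In the other direction, we use the following case of Hrushovski's Mordell--Lang theorem. An algebro-geometric proof was given by Pink and Roessler \cite{PR04}.

\begin{Theorem}[{\cite[Theorem 1.1]{Hru96}}]\label{mm}
Let $A$ be an abelian variety over $k$, and let $Z\subset A$ be an irreducible closed subvariety in which $Z\cap A[p']$ is dense. Then there are an algebraic subgroup $C\subset A$, a semiabelian variety $G_0$ over $\Fb$, a subvariety $Z_0\subset G_0$ and a homomorphism $h:C\to G_{0,k}$ such that $Z$ is a translate of $h^{-1}(Z_{0,k})$.
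\end{Theorem}

\begin{Lemma}\label{few}
Let $N\subset A$ be a simple abelian subvariety that is not isotrivial, and let $D\subset A$ be a closed subset containing no translate of $N$. Then $D\cap A[p']$ lies in a finite union of cosets $a_j+C_j[p']$, where $a_j\in A[p']$ and the $C_j$ are proper abelian subvarieties of $A$.
\end{Lemma}

\begin{proof}
Apply Theorem~\ref{mm} to a component $Z$ of the closure of $D\cap A[p']$. If $C=A$, then $h(N)$ is defined over $\Fb$, and so $h(N)=0$. But then $Z$ is stable under $N$, contrary to the hypothesis on $D$. So $C\ne A$, and $Z$ lies in a translate of a proper abelian subvariety.
\end{proof}

The Jacobian of a curve can be isotrivial even when the curve is not defined over $\Fb$. The next lemma deals with this. It follows Tamagawa's use of ordinary Prym varieties and an infinitesimal Torelli argument in \cite{Tam04}.

\begin{Lemma}\label{prym}
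If $X$ is not defined over $\Fb$, then it has an \'etale cover whose Jacobian is not isotrivial.
\end{Lemma}

\begin{proof}
With a level structure of level at least three and prime to $p$, the curve $X$ gives a non-closed point of a fine moduli scheme over $\Fb$. Let $S$ be the smooth locus of the closure of that point, and let $\mathcal X\to S$ be the universal curve, so that $X$ is a geometric generic fibre. Fix $s\in S(\Fb)$, put $C=\mathcal X_s$, and let $\omega$ be the canonical bundle of $C$. The moduli scheme is \'etale over the moduli stack and $\dim S>0$, so some tangent vector to $S$ at $s$ has a non-zero Kodaira--Spencer class
\[
\xi\in H^1(C,\omega^{-1})=H^0(C,\omega^{\otimes2})^\vee.
\]

For non-zero $L\in J_C$, consider the pairing $\mu_L(v,w)=\xi(vw)$ between $H^0(\omega\otimes L)$ and $H^0(\omega\otimes L^{-1})$. These spaces have constant dimension, so $\mu_L\ne0$ is an open condition. It holds for some $L$. Indeed, as $\dim|\omega^{\otimes2}|\ge2$, there is a quadratic differential outside the kernel of $\xi$ with two distinct zeros $x_1,x_2$. Write its divisor as $E_1+E_2$, where $E_i$ is effective of degree $2g-2$ and contains $x_i$. The divisors $E_1$ and $E_1-x_1+x_2$ are not both canonical, so after exchanging the two points if necessary we may assume that $L=\OO(E_1)\otimes\omega^{-1}$ is non-trivial. Then $\mu_L\ne0$.

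By Lemma~\ref{count}, for large $\ell$ there is a point $\eta\in J_C$ of order $\ell$ such that $\mu_\eta\neq0$ and no non-zero multiple of $\eta$ lies on $\Theta_C$. After replacing $S$ by a connected \'etale neighbourhood of $s$, the cover determined by $\eta$ extends to a cyclic \'etale cover $f:\mathcal Y\to\mathcal X$. Let $\mathcal P$ be the identity component of the kernel of $\Nm:J_{\mathcal Y}\to J_{\mathcal X}$. It is a polarized abelian scheme over $S$, and $J_{\mathcal X}\times\mathcal P\to J_{\mathcal Y}$ is an isogeny of $\ell$-power degree. This identifies $H^1(\mathcal P_s,\OO)$ with $\bigoplus_{j\not\equiv0}H^1(C,\eta^{\otimes j})$, so $\mathcal P_s$ is ordinary by \eqref{frob}. It also identifies the cotangent space of $\mathcal P_s$ with $\bigoplus_{j\not\equiv0}H^0(\omega\otimes\eta^{\otimes j})$. The Kodaira--Spencer class of $J_{\mathcal Y}$ in our tangent direction is the bilinear form $(v,w)\mapsto(f^*\xi)(vw)$ on the differentials of $\mathcal Y_s$. Between the summands $j=1$ and $j=-1$ it equals $\ell\mu_\eta\ne0$. So the Kodaira--Spencer map of $\mathcal P$ at $s$ is non-zero.

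Suppose that the geometric generic fibre $\mathcal P_k$ is isotrivial. It is ordinary, so there is an isogeny $A_{0,k}\to\mathcal P_k$ with $A_0$ ordinary over $\Fb$. The kernel is the product of a group of torsion points and a subgroup scheme of some $\mu_{p^m}^{\dim A_0}$, and both are defined over $\Fb$. Hence $\mathcal P_k$ is defined over $\Fb$, and so are its polarization and any level structure. After a further \'etale base change, $\mathcal P$ is classified by a map from $S$ to a fine moduli scheme of polarized abelian varieties. This map sends the generic point to a closed point, so it is constant, as $S$ is integral. This contradicts the previous paragraph. Therefore $\mathcal P_k$ is not isotrivial, and neither is the Jacobian of $\mathcal Y_k$.
\end{proof}

\section{Fundamental groups}

All homomorphisms from fundamental groups are assumed continuous. A character $\chi:\pi_1(X)\to\Fb^{\,*}$ defines a local system of rank one, and hence a line bundle $L_\chi$ on $X$. By Kummer theory, $\chi\mapsto L_\chi$ identifies the group of characters with $J[p']$, compatibly with pullback to covers. The following link with the theta divisor is standard (see \cite{Ray02,Tam03}).

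\begin{Lemma}\label{hw}
For $\chi\ne1$ we have $\dim H^1(\pi_1(X),\chi)\le g-1$, with equality if and only if $p^iL_\chi\notin\Theta_X$ for all $i\ge0$.
\end{Lemma}

\begin{proof}
Suppose that $\chi$ takes values in $\F_q$, with $q=p^m$. There is an exact sequence of \'etale sheaves
\[
0\longrightarrow\F_q(\chi)\longrightarrow L_\chi\xrightarrow{F^m-1}L_\chi\longrightarrow0 .
\]
As $H^0(X,L_\chi)=0$, it identifies $H^1(\pi_1(X),\F_q(\chi))$ with the fixed vectors of the $q$-linear map $F^m$ on the $(g-1)$-dimensional space $H^1(X,L_\chi)$. These have dimension at most $g-1$ over $\F_q$, with equality exactly when $F^m$ is bijective. Now apply \eqref{frob} to each of the $m$ factors of $F^m$.
\end{proof}

Let $X,X'$ be projective curves of the same genus $g\ge2$, and let $\phi:\pi_1(X)\to\pi_1(X')$ be a surjection. Composition with $\phi$ is injective on characters. It is bijective, since both groups have $N^{2g}$ characters of order dividing $N$ for $N$ prime to $p$. Its inverse is an isomorphism
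\[
\psi:J[p']\longrightarrow J'[p'] .
\]

\begin{Lemma}\label{transfer}
If $x\in\Theta_X\cap J[p']$ is non-zero, then $p^i\psi(x)\in\Theta_{X'}$ for some $i\ge0$.
\end{Lemma}

\begin{proof}
Let $\chi'$ be the character corresponding to $\psi(x)$. Inflation embeds $H^1(\pi_1(X'),\chi')$ in $H^1(\pi_1(X),\chi'\circ\phi)$, which has dimension less than $g-1$ by Lemma~\ref{hw}. Apply the same lemma on $X'$.
\end{proof}

For an \'etale cover $Y'\to X'$, the subgroup $\phi^{-1}(\pi_1(Y'))$ defines a cover $Y\to X$ of the same degree, which we call the \emph{corresponding} cover. The curves $Y,Y'$ have the same genus, and $\phi$ restricts to a surjection $\pi_1(Y)\to\pi_1(Y')$. The resulting isomorphism $\psi_Y$ is compatible with $\psi$ under pullback.

To pass from affine curves to projective ones, we use a theorem of Hu, Yang and Zong. For isomorphisms it is due to Tamagawa \cite{Tam03}. We write $\pit$ for the tame fundamental group, which is the full \'etale fundamental group for a projective curve.

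\begin{Theorem}[{\cite[\S3]{HYZ}; see also \cite{Yan20}}]\label{inertia}
Let $U,U'$ be affine hyperbolic curves of the same type over algebraically closed fields of characteristic $p$. A surjection $\pit(U)\to\pit(U')$ maps each inertia subgroup at a puncture of $U$ onto an inertia subgroup at a puncture of $U'$.
\end{Theorem}

We now have what we need for the first result.

\begin{Theorem}\label{main}
Let $U$ be a hyperbolic curve of type $(g,n)$ over $\Fb$, and let $U'$ be a curve of the same type over an algebraically closed field $k$ of characteristic $p$. If there is an open homomorphism $\phi:\pit(U)\to\pit(U')$, then $U'$ is defined over $\Fb$.
\end{Theorem}

\begin{proof}
First we reduce to a surjection between the groups of projective curves. Let $d$ be the index of the image of $\phi$. The associated tame cover of $U'$ has first $\ell$-adic Betti number $d(2g-2+n)+\epsilon$, where $\epsilon=2$ if $n=0$ and $\epsilon=1$ otherwise. This is at most the first Betti number $2g-2+n+\epsilon$ of $U$. So $d=1$ and $\phi$ is surjective.

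Suppose that $n>0$, and take $\ell\ge5$. By the standard presentation of the pro-$\ell$ fundamental group, $\pit(U')$ has a finite quotient $G$ in which every inertia subgroup has image of order $\ell$. One can take the abelianization modulo $\ell$ if $n\ge2$, and the Heisenberg group of order $\ell^3$ if $n=1$. Let $X'$ and $X$ be the smooth compactifications of the resulting $G$-covers of $U'$ and $U$. By Theorem~\ref{inertia}, the second cover also has ramification index $\ell$ at every puncture, and $\phi$ induces a surjection $\pi_1(X)\to\pi_1(X')$. By the Riemann--Hurwitz formula, $X$ and $X'$ have the same genus, which is at least two. If $X'$ is defined over $\Fb$, then so are its automorphisms, and hence so are $X'/G$ and the branch locus. Then $U'$ is defined over $\Fb$.

It therefore suffices to treat a surjection $\phi:\pi_1(X)\to\pi_1(X')$, where $X$ and $X'$ are projective of the same genus $g\ge2$ and $X$ is a curve over $\Fb$. Suppose that $X'$ is not defined over $\Fb$. By Lemma~\ref{prym}, after passing to corresponding covers we may assume that $J'$ is not isotrivial. It then has a simple abelian subvariety $N$ that is not isotrivial.

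Next we choose covers on which both theta divisors have good slices. Let $\mathcal A$ consist of $J$ and the finitely many abelian subvarieties of codimension one that have a translate contained in $\Theta_X$. Apply Lemma~\ref{pair} to $\psi$, the bundles $B_X,B_{X'}$ and the sets $\mathcal A,\{N\}$. It gives corresponding cyclic covers $f:Y\to X$ and $f':Y'\to X'$, with pullback maps $u,u'$. For $y\in J_Y$ and $y'\in J_{Y'}$, put
\[
D_y=\{x\in J:y+u(x)\in\Theta_Y\},\qquad D'_{y'}=\{x'\in J':y'+u'(x')\in\Theta_{Y'}\}.
\]
By \eqref{slice}, there is a dense open set $W'\subset J_{Y'}$ such that $D'_{y'}$ contains no translate of $N$ for $y'\in W'$.

We claim that there is a dense open set $W\subset J_Y$ such that, for $y\in W$, the set $D_y$ is a non-empty divisor all of whose components generate $J$. Since $J\in\mathcal A$, we have $D_y\ne J$ for general $y$. Then $D_y$ is the support of a divisor algebraically equivalent to the ample divisor $u^*\Theta_Y$, so it is non-empty and of bounded degree. A component that does not generate $J$ is a translate of an abelian subvariety $A$ of codimension one and bounded degree. There are finitely many such $A$: effective divisors of bounded degree lie in finitely many N\'eron--Severi classes, and $A$ is the reduced identity component of the kernel of the map $J\to J^\vee$ attached to its class. For each such $A$, the set of $y$ for which $D_y$ contains a translate of $A$ is closed by \eqref{closed}. If $A\in\mathcal A$, it is a proper subset by the choice of $f$. If $A\notin\mathcal A$, it does not contain $0$, by \eqref{sum}. This proves the claim.

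Apply Lemma~\ref{count} to the complements of $W$ and $W'$. It gives a point $y\in W$ of large prime order such that every non-zero multiple of $y'=\psi_Y(y)$ lies in $W'$. There are finitely many sets $D'_{p^iy'}$ with $i\ge0$, and none contains a translate of $N$. By Lemma~\ref{few}, their prime-to-$p$ torsion points lie in a finite union
\[
\Sigma=\bigcup_{j=1}^{s}\,(a_j+C_j[p'])\subset J'[p'],
\]
where the $C_j$ are proper abelian subvarieties of $J'$. Multiplication by $p$ is an automorphism of $J'[p']$, and each of these cosets has a finite orbit under it. So we may enlarge $\Sigma$ to arrange that $p\Sigma=\Sigma$. We may also arrange that $\Sigma$ contains $\psi(x)$ for the finitely many $x\in J[p']$ with $y+u(x)=0$.

Now let $x\in D_y\cap J[p']$. If $y+u(x)\ne0$, then Lemma~\ref{transfer} for $Y$ and $Y'$ gives an $i\ge0$ such that
\[
p^iy'+u'(p^i\psi(x))=p^i\psi_Y(y+u(x))\in\Theta_{Y'} .
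\]
This says that $p^i\psi(x)\in D'_{p^iy'}$. So in all cases $\psi(x)\in\Sigma$.

On the other hand, $J$ is an abelian variety over $\Fb$ and $D_y$ has a component that generates it. Fix any $\ell$. By Lemma~\ref{many}, the set $D_y\cap J[p']$ projects onto $J[\ell^\infty]$. Hence $\Sigma$ projects onto $J'[\ell^\infty]$, which is then a union of $s$ cosets of the groups $C_j[\ell^\infty]$. Counting the points killed by $\ell^m$ gives $\ell^{2gm}\le s\,\ell^{(2g-2)m}$ for all $m$, a contradiction.
\end{proof}

\begin{Remark}
Hyperbolicity is needed, since all ordinary elliptic curves in characteristic $p$ have isomorphic fundamental groups. The roles of $U$ and $U'$ cannot be exchanged either: the tame fundamental group of any curve surjects onto that of each of its smooth specializations over $\Fb$.
\end{Remark}

The second result follows from the first by a Noetherian argument.

\begin{Theorem}\label{finite}
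Let $U$ be a hyperbolic curve of type $(g,n)$ over $\Fb$. There are finitely many curves $U_1,\dots,U_s$ over $\Fb$, and finitely many finite groups $G_1,\dots,G_m$ that are not quotients of $\pit(U)$, such that the following are equivalent for a curve $U'$ of type $(g,n)$ over an algebraically closed field $k\supset\Fb$:
\begin{enumerate}
\item there is an open homomorphism $\pit(U)\to\pit(U')$;
\item none of $G_1,\dots,G_m$ is a quotient of $\pit(U')$;
\item $U'\simeq U_i\otimes k$ for some $i$.
\end{enumerate}
In particular, every smooth curve over $k$ whose tame fundamental group is isomorphic to $\pit(U)$ is one of the $U_i\otimes k$.
\end{Theorem}

\begin{proof}
Let $M$ be the coarse moduli scheme over $\Fb$ of smooth $n$-pointed curves of genus $g$. The tame fundamental group does not change under extension of algebraically closed fields, so each point $x\in M$ has a well-defined group $\pit(x)$. For a finite group $G$, the set $M_G$ of points $x$ such that $G$ is a quotient of $\pit(x)$ is open (\cite[Proposition 4.2]{Ste96}, \cite[\S2.2]{HYZ}). Let $T$ be the complement of the union of the $M_G$, where $G$ runs over the finite groups that are not quotients of $\pit(U)$. It is closed. As $M$ is Noetherian, finitely many of these groups $G_1,\dots,G_m$ already give the same union. So (2) says that the moduli point of $U'$ lies in $T$.

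An open homomorphism as in (1) is surjective, as we saw in the proof of Theorem~\ref{main}, so (1) implies (2). Conversely, let $x\in T$. For each finite quotient $G$ of $\pit(x)$, the set of surjections $\pit(U)\to G$ is non-empty, and it is finite because $\pit(U)$ is topologically finitely generated. An element of the inverse limit of these sets is a surjection $\pit(U)\to\pit(x)$. So (2) implies (1).

By Theorem~\ref{main}, every point of $T$ is a closed point of $M$. This applies to the generic points of the components of $T$, so $T$ is finite. Taking the $U_i$ to be the curves given by the points of $T$, we get the equivalence with (3). The last assertion follows, since the tame fundamental group of a hyperbolic curve determines its type \cite{Tam03}.
\end{proof}

\begin{Remark}
The proof does not use the finiteness theorem of \cite{Tam04}, so it gives a new proof of that theorem. In the language of \cite{Yan20}, Theorem~\ref{finite} says that the group of a curve over $\Fb$ has finite closure in the moduli space of tame fundamental groups of smooth curves of type $(g,n)$, and that only closed points of $M$ map to this closure. The Hom-version of Tamagawa's conjecture predicts that the $U_i$ are exactly the Frobenius twists of $U$. Our argument does not identify them.
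\end{Remark}

\end{document}
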